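\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sn}[1]{[\![#1]\!]}

\title{Uniform bounds of Bloch semigroups and nonlinear stability of cellular patterns under nonlocalized strains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider stationary solutions of parabolic systems on $\R^d$ that are periodic with respect to a lattice of full rank, such as hexagons. If the pattern and the system are even, or if the system is a gradient flow, we prove that diffusive spectral stability implies nonlinear stability under all small bounded perturbations, and under all deformations with small bounded gradient. No spatial decay is required. We also prove that the local lattice follows the Cross--Newell phase diffusion system for all time. The linear input is a bound for a family of analytic semigroups that is uniform in the complex Bloch parameter. We verify the hypotheses for hexagons of the Swift--Hohenberg equation, and show by an example that spectral stability alone is not sufficient.
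\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The linearization of a parabolic system at a spatially periodic pattern has no spectral gap, and most of the nonlinear stability theory gains decay from spatial localization of the perturbation. This approach goes back to Schneider \cite{S1}; see \cite{S2,Ue} for higher dimensions. In one dimension the localization has been removed step by step. Different wavenumbers at $\pm\infty$ were treated for the Ginzburg--Landau equation in \cite{BK,GM}, phase offsets in \cite{JNRZ,SSSU}, bounded perturbations in \cite{HRS,dR}, and large bounded modulations in \cite{AR}. De Rijk \cite[\S6.5]{dR} conjectured that stability under bounded perturbations extends to planar wave trains in higher dimensions. De Rijk and van Winden \cite{dRvW} recently proved it for planar fronts. In all these nonlocalized results the wave has a single, scalar phase.

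A cellular pattern in $\R^d$, such as a hexagonal array of spots, has $d$ phases. They form a displacement field, which is expected to obey a quasilinear parabolic \emph{system}, the phase diffusion system of Cross and Newell \cite{CN,Ho}. This system has in general neither a maximum principle nor a Cole--Hopf transformation. The closest earlier work is that of Melinand and Rodrigues \cite{MR} on doubly periodic waves in the plane. They cover traveling patterns, which we do not, and they obtain sharp asymptotics. Their perturbations are localized or critically nonlocalized, so that the strain still decays at infinity. The rigorous justifications of phase equations in \cite{DSSS,MS} concern one phase and long but finite times.

To our knowledge the following two questions have been open, even for hexagons of the Swift--Hohenberg equation. Is a spectrally stable cellular pattern Lyapunov stable in the supremum norm? If the pattern is deformed by a small strain that does not decay at infinity, does it stay free of defects and follow the phase diffusion system for all time? We answer both questions affirmatively for even patterns and for gradient systems, and we show that the first answer is negative in general.

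Our starting point is the method of Latushkin and Pogan \cite{LP} for families of analytic semigroups near a semisimple eigenvalue. They bound the stable part by a contour integral containing a vertical segment. They move the critical part to a fixed finite-dimensional space by Kato's transformation, and there they give up part of the decay rate to obtain a constant independent of the parameter. Their theorems concern bounded perturbations with one real parameter, and they do not apply to Bloch operators as stated. We carry out their method for $d$ complex parameters.

We study the system
\begin{equation}\label{eq}
u_t=\cD(\nabla)u+f(u),\qquad x\in\R^d,\quad u\in\R^N,
\end{equation}
where $f$ is smooth and $\cD$ is a real $N\times N$ matrix polynomial of degree $2m$ with principal part $\cD_{2m}$. Reaction-diffusion systems and the Swift--Hohenberg equation are of this form.

\medskip\noindent{\bf Hypothesis (H1).} For $\xi\in\R^d\setminus\{0\}$ the eigenvalues of $\cD_{2m}(i\xi)$ have negative real parts. Equation \eqref{eq} has a smooth stationary solution $u_*$, periodic with respect to a lattice $\Gamma$ of rank $d$, and $\partial_1u_*,\dots,\partial_du_*$ are linearly independent.

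\medskip
Let $\T=\R^d/\Gamma$, let $\Gamma^*$ be the dual lattice, and let $B$ be the closed Voronoi cell of $\Gamma^*$ at the origin. The linearization $L=\cD(\nabla)+f'(u_*)$ gives rise to the Bloch operators
\[
L(z)=\cD(\nabla+iz)+f'(u_*),\qquad z\in\C^d,
\]
acting on functions on $\T$. We impose the usual condition of diffusive spectral stability.

\medskip\noindent{\bf Hypothesis (H2).}
\begin{enumerate}
\item[(i)] Zero is an eigenvalue of $L(0)$ of algebraic multiplicity $d$, and the rest of $\sigma(L(0))$ lies in the open left half-plane.
\item[(ii)] There is $\kappa_0>0$ such that $\re\sigma(L(\xi))\le-\kappa_0|\xi|^2$ for all $\xi\in B$.
\end{enumerate}

\noindent{\bf Hypothesis (H3).} One of the following holds:
\begin{enumerate}
\item[(a)] $\cD(-\xi)=\cD(\xi)$ and $u_*(-x)=u_*(x)$;
\item[(b)] $\cD(\nabla)$ is formally self-adjoint and $f$ is a gradient.
\end{enumerate}

We use (H3) only to show, in Lemma~\ref{l2.1}, that the pattern stays at rest when its lattice is strained. That lemma gives a smooth family $P(y,F)$, for $y\in\T$ and small $F\in\R^{d\times d}$, such that $P(\cdot,0)=u_*$ and $P(x+Fx,F)$ is a stationary solution. Our first main result reads as follows. All norms without a subscript on functions of $x$ are supremum norms.

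\begin{theorem}\label{t1.1}
Assume Hypotheses (H1)--(H3) and let $\gamma\in[0,1]$. There are $\eps_0,C>0$ with the following property. Let $0<\eps\le\eps_0$, and let $u_0\in L^\infty$ and $\psi_0:\R^d\to\R^d$ satisfy
\begin{equation}\label{data}
|\psi_0(x)-\psi_0(x')|\le\eps\min\{|x-x'|,|x-x'|^\gamma\},\qquad \|u_0-u_*(\cdot+\psi_0)\|\le\eps .
\end{equation}
Then the solution of \eqref{eq} with $u(0)=u_0$ is global, and there are smooth maps $\phi(t):\R^d\to\R^d$ such that, for all $t\ge0$,
\begin{gather}
\|u(t)-P(\cdot+\phi(t),\nabla\phi(t))\|\le C\eps(1+t)^{\gamma/2-1},\label{main1}\\
\|\phi(t)-\psi_0\|\le C\eps(1+t)^{\gamma/2},\qquad\|\nabla^j\phi(t)\|\le C\eps(1+t)^{(\gamma-j)/2},\quad j=1,2.\label{main2}
\end{gather}
\end{theorem}

For $\gamma=1$ the displacement $\psi_0$ is an arbitrary map with small Lipschitz constant. The solution then remains close to $u_*$ composed with the diffeomorphism $x\mapsto x+\phi(x,t)$, so no defect ever forms. Taking $\gamma=0$ and $\psi_0=0$ answers the first question.

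\begin{corollary}\label{c1.2}
Assume Hypotheses (H1)--(H3). If $\|u_0-u_*\|$ is sufficiently small, then $\|u(t)-u_*\|\le C\|u_0-u_*\|$ for all $t\ge0$.
\end{corollary}

Appendix~\ref{sA} shows that this corollary is false without (H3). Next we turn to the phase diffusion system
\begin{equation}\label{CN}
\psi_t=\sA(\nabla\psi)\nabla^2\psi,\qquad\psi(0)=\psi_0,
\end{equation}
whose coefficients are defined by the cell problem \eqref{cell} below. Lemma~\ref{l3.3} provides a global solution $\bar\psi$.

\begin{theorem}\label{t1.3}
In Theorem~\ref{t1.1} with $\gamma=1$ and $\eps_0$ small enough, one also has
\begin{equation}\label{valid}
\|\nabla^j(\phi(t)-\bar\psi(t))\|\le C\eps\,t^{3/8-j/2},\qquad t\ge1,\quad j=0,1,2.
\end{equation}
If $\psi_0$ is positively homogeneous of degree one, then $\bar\psi(x,t)=\sqrt t\,\Psi(x/\sqrt t)$ for some $\Psi$, and $\nabla\phi(\sqrt t\,\cdot,t)\to\nabla\Psi$ uniformly as $t\to\infty$.
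\end{theorem}

The natural size of $\nabla^j\bar\psi$, $j=1,2$, is $t^{1/2-j/2}$, so \eqref{valid} identifies the leading order for all time. We do not claim that the exponent $3/8$ is optimal. The last assertion describes, for example, the self-similar mixing of two differently strained lattices that meet along a plane.

Our application is the planar Swift--Hohenberg equation
\begin{equation}\label{SH}
u_t=-(1+\Delta)^2u+\mu\delta^2u+\delta u^2-u^3.
\end{equation}
Put $k_j=(\cos\frac{j\pi}3,\sin\frac{j\pi}3)$ and $h(x)=\sum_{j=0}^5e^{ik_j\cdot x}$.

\begin{proposition}\label{p1.4}
Let $-\frac1{15}<\mu<\frac{16}3$ and $A=\frac1{15}(1+\sqrt{1+15\mu})$. For all sufficiently small $\delta>0$, equation \eqref{SH} has a hexagonal pattern $u_*=\delta Ah+O(\delta^3)$ that satisfies Hypotheses (H1)--(H3). Hence Theorems~\ref{t1.1} and \ref{t1.3} and Corollary~\ref{c1.2} hold for it, with constants depending on $\mu$ and $\delta$.
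\end{proposition}

In the nonlinear argument we let the displacement solve \eqref{CN} exactly and correct it by small jumps at the times $n\tau$, where $\tau$ is large and fixed. During one step the modulated pattern is locally close to a translate of $u_*$. The linear theory then shows that the remainder becomes almost a slowly varying displacement, and the jump removes it. The idea of forcing the phase equation so as to absorb the remainder is taken from \cite{dRvW}. Readjusting the leading term at discrete times is in the spirit of \cite{BK}. Small Lipschitz data are the scale-invariant class for systems like \eqref{CN}, as in the work of Koch and Lamm \cite{KL}.

\medskip\noindent{\bf Plan of the paper.} Section~\ref{s2} contains the linear estimates. In Section~\ref{s3} we solve \eqref{CN} with prescribed jumps. Theorems~\ref{t1.1} and \ref{t1.3} are proved in Section~\ref{s4}, and Proposition~\ref{p1.4} in Section~\ref{s5}.

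\medskip\noindent{\bf A glossary of notation.} The H\"older seminorm on $\R^d$ is $[\,\cdot\,]_\alpha$. We write $q=\nabla u_*$, an $N\times d$ matrix, and $(\nabla\psi)_{ai}=\partial_i\psi^a$. The Bloch operators act in $\X=H^d(\T;\C^N)\subset C(\T;\C^N)$ with domain $H^{d+2m}$. They have compact resolvents. The Riesz projection of $L(0)$ at zero is $\Pi_0$; by (H2) its range is spanned by the columns of $q$. We fix $0\le\eta\in C_c^\infty(\{|x|<1\})$ with integral one, let $J_\rho$ be convolution with $\rho^{-d}\eta(\cdot/\rho)$, and put $J=J_1$.

\section{Norm estimates of the family of Bloch semigroups}\label{s2}

Hypotheses (H1)--(H3) are in force in Sections~\ref{s2}--\ref{s4}. For $0<t\le1$ the fundamental solution of $\partial_t-\cD(\nabla)$ satisfies
\[
|\nabla^jG_t(x)|\le C_jt^{-(d+j)/2m}\exp\big(-c(|x|t^{-1/2m})^{2m/(2m-1)}\big),
\]
see \cite[Chapter 9]{Fr}. Hence \eqref{eq} is locally well posed in $L^\infty$, its solutions continue as long as they are bounded, and $e^L$ maps $L^\infty$ boundedly into $C_b^d$. By Gronwall's inequality, a bounded solution of $w_t=\cD(\nabla) w+V(x,t)w+g$ satisfies
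\begin{equation}\label{short}
\|\varpi w(t)\|\le Ce^{Ct}\Big(\|\varpi w(0)\|+\int_0^t\|\varpi g(s)\|\,ds\Big)
\end{equation}
for $\varpi=1$ and for $\varpi=e^{-|x-x_0|}$. Here $C$ depends only on $\cD$ and a bound for $V$.

\subsection{Strained patterns and the phase diffusion system}
Write $\cD_F=\cD((I+F)^T\nabla_y)$.

\begin{lemma}\label{l2.1}
There is a smooth function $P(y,F)$, defined for $y\in\T$ and small $F$, with $P(\cdot,0)=u_*$ and $\cD_FP+f(P)=0$.
\end{lemma}

\begin{proof}
In case (a) the kernel of $L(0)$ consists of odd functions. Thus $L(0)$ is invertible on even functions, and the implicit function theorem applies in that class.

In case (b) we solve $\cD_FP+f(P)+(\partial_yP)c=0$, $\Pi_0(P-u_*)=0$ for $P$ and $c\in\R^d$. This is possible because $(v,c)\mapsto(L(0)v+qc,\Pi_0v)$ is an isomorphism onto $\X\times\operatorname{Im}\Pi_0$. The function $\cD_FP+f(P)$ is the $L^2$ gradient of a translation invariant functional, so it is orthogonal to $(\partial_yP)c$. Hence $(\partial_yP)c=0$, and $c=0$ by (H1). Elliptic regularity gives smoothness in both cases.
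\end{proof}

By the chain rule, $\cD(\nabla)[P(x+\psi,\nabla\psi)]$ is a polynomial in $\nabla^2\psi,\dots,\nabla^{2m+1}\psi$ whose coefficients are smooth functions of $(y,F)=(x+\psi,\nabla\psi)$. Its constant term is $\cD_FP$. Denote its term linear in $\nabla^2\psi$ by $\mathsf B(y,F)\nabla^2\psi$. For each $H\in\R^d\otimes\operatorname{Sym}^2\R^d$ we define $Q(\cdot,F)H$ and $\sA(F)H\in\R^d$ by
\begin{equation}\label{cell}
\big(\cD_F+f'(P)\big)QH+\mathsf BH=(\partial_yP)\,\sA(F)H,\qquad\Pi_0QH=0 .
\end{equation}
The isomorphism used in the last proof shows that this problem is uniquely solvable for small $F$, with $Q$ and $\sA$ smooth. We put
\[
\cU[\psi]=P(x+\psi,\nabla\psi)+Q(x+\psi,\nabla\psi)\nabla^2\psi,\qquad
\cR[\psi]=(\partial_t-\cD(\nabla))\cU[\psi]-f(\cU[\psi]).
\]
This is the classical two-scale ansatz, cf.\ \cite{CN,DSSS}.

\begin{lemma}\label{l2.2}
If $\nabla\psi$ is small and $|\nabla^j\psi|\le1$ for $2\le j\le 2m+2$, then
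\[
\big|\cR[\psi]-\partial_yP\,(\psi_t-\sA(\nabla\psi)\nabla^2\psi)\big|\le C\Big(|\nabla\psi_t|+|\nabla^2\psi_t|+|\psi_t||\nabla^2\psi|+|\nabla^2\psi|^2+\sum_{j=3}^{2m+2}|\nabla^j\psi|\Big).
\]
\end{lemma}

\begin{proof}
Up to terms bounded by the right-hand side, we have $\partial_t\cU=\partial_yP\,\psi_t$,
\[
\cD(\nabla)\cU=\cD_FP+(\mathsf B+\cD_FQ)\nabla^2\psi,\qquad f(\cU)=f(P)+f'(P)Q\nabla^2\psi .
\]
Now use Lemma~\ref{l2.1} and \eqref{cell}.
\end{proof}

Define the $d\times d$ matrix $a(z)$ by $a(z)b=\sA(0)(b\otimes z\otimes z)$. The derivative of $\cU$ at zero maps $be^{i\xi\cdot x}$ to $e^{i\xi\cdot x}Y(\xi)b$, where $Y$ is a polynomial in $\xi$ with smooth periodic coefficients and $Y(0)=q$. Apply Lemma~\ref{l2.2} to $\psi=s\re(be^{i\xi\cdot x})$, $b\in\C^d$, and differentiate at $s=0$. This gives
\begin{equation}\label{quasi}
L(z)Y(z)=-q\,a(z)+O(|z|^3)
\end{equation}
for small real $z$. Since $L(z)Y(z)+q\,a(z)$ is a polynomial in $z$, the relation holds in $\X$ and for complex $z$.

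\subsection{Uniform bounds in the Bloch parameter}
The proof of the next lemma follows \cite[Lemma 2.4 and Section 3.2]{LP}.

\begin{lemma}\label{l2.3}
{\rm(i)} There are $r_0,\nu,\kappa,C>0$ and bounded analytic functions $U(z)\in\mathcal B(\X)$, $K(z)\in\C^{d\times d}$ and $\ell(z)\in\mathcal B(\X,\C^d)$ on $|z|<r_0$, with $U(0)=I$, such that for $z=\xi+i\zeta$ and $t\ge1$
\begin{equation}\label{unif}
\|e^{tL(z)}-U(z)q\,e^{tK(z)}\ell(z)\|_{\mathcal B(\X)}\le Ce^{-\nu t},\qquad |e^{tK(z)}|\le Ce^{(-\kappa|\xi|^2+C|\zeta|^2)t}.
\end{equation}
Moreover, $\re\sigma(a(\xi))\ge\kappa_0|\xi|^2$ for all $\xi\in\R^d$.

{\rm(ii)} Every compact set $Z\subset\R^d\setminus\Gamma^*$ has a complex neighborhood on which $\|e^{tL(z)}\|_{\mathcal B(\X)}\le Ce^{-\nu t}$ for $t\ge1$, with some $C,\nu>0$.
\end{lemma}

\begin{proof}
By (H1) there is $\theta>\pi/2$ such that $|(\lambda-\cD_{2m}(ik))^{-1}|\le C(|\lambda|+|k|^{2m})^{-1}$ for $|\arg\lambda|\le\theta$ and $k\in\Gamma^*$. The operator $L(z)-\cD_{2m}(\nabla)$ has lower order. A Neumann series therefore gives $\|(\lambda-L(z))^{-1}\|\le C/|\lambda|$ in a sector $|\arg(\lambda-\lambda_0)|\le\theta$, uniformly for $z$ in any bounded set.

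Given $\nu>0$, consider the contour formed by the parts of the two boundary rays of this sector lying in $\re\lambda\le-\nu$ and the vertical segment that joins them. The region between the contour and the sector is compact. If the segment lies in the resolvent set for all $z$ in a compact set, then the resolvent is bounded on it by continuity. The integral of $e^{\lambda t}(\lambda-L(z))^{-1}$ over the contour is then $O(e^{-\nu t})$ for $t\ge1$, uniformly in $z$.

The spectrum of $L(\xi)$ is $\Gamma^*$-periodic in $\xi$. By (H2)(ii), for small $\nu$ there is no spectrum on or to the right of the contour when $z\in Z$. This persists in a neighborhood of $Z$, and (ii) follows.

For (i), choose $\nu$ so that the nonzero spectrum of $L(0)$ lies in $\re\lambda<-2\nu$. For small $z$ the spectrum in $\re\lambda\ge-\nu$ consists of $d$ eigenvalues near zero, with an analytic Riesz projection $\Pi(z)$. Thus $e^{tL(z)}=e^{tL(z)}\Pi(z)+O(e^{-\nu t})$. Kato's transformation \cite[Section II.4.2]{Ka},
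\[
U(z)=\Pi(z)\Pi_0+(I-\Pi(z))(I-\Pi_0),
\]
is invertible for small $z$, and the columns of $U(z)q=\Pi(z)q$ form a basis of $\operatorname{Im}\Pi(z)$. Define $K$ and $\ell$ by $L(z)U(z)q=U(z)qK(z)$ and $\Pi(z)=U(z)q\,\ell(z)$. This gives the first estimate in \eqref{unif}.

Apply $\Pi(z)$ to \eqref{quasi}. Since $\ell(z)q=I$, we get $K(z)\ell(z)Y(z)=-a(z)+O(|z|^3)$, where $\ell(z)Y(z)=I+O(|z|)$. Hence
\[
K(z)=-a(z)+O(|z|^3).
\]
For real $\xi$ we have $s^{-2}K(s\xi)\to-a(\xi)$ as $s\to0$, and $\sigma(K(s\xi))\subset\sigma(L(s\xi))$. So (H2)(ii) yields $\re\sigma(a(\xi))\ge\kappa_0|\xi|^2$. By compactness of the unit sphere and homogeneity,
\begin{equation}\label{par}
|e^{-ta(\xi)}|\le Me^{-\kappa_0|\xi|^2t/2},\qquad\xi\in\R^d,\ t\ge0 .
\end{equation}
Finally $|K(z)+a(\xi)|\le C(|\xi||\zeta|+|\zeta|^2+|z|^3)$. Gronwall's inequality and \eqref{par} give the second estimate in \eqref{unif}, with $\kappa=\kappa_0/4$, once $r_0$ is small.
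\end{proof}

\subsection{Estimates in the supremum norm}

\begin{lemma}\label{l2.4}
The semigroup $e^{tL}$ is bounded on $L^\infty(\R^d)$. For $g\in L^\infty$ and $t\ge2$ there is $\varsigma:\R^d\to\R^d$ such that
\[
\|\varsigma\|+t^{1/2}\|\nabla\varsigma\|+t^{1/2}\|e^{tL}g-q\varsigma\|\le C\|g\|.
\]
\end{lemma}

\begin{proof}
After applying $e^L$ we may assume that $\|g\|_{C^d_b}\le1$ and $t\ge1$. Choose $\chi_0\in C_c^\infty$ whose $\Gamma$-translates sum to one, and put $g_l=g\chi_0(\cdot-l)$ for $l\in\Gamma$. By \eqref{short}, $e^{tL}g=\sum_le^{tL}g_l$ pointwise. The Bloch transform of $g_l$ is
\[
\sum_{l'\in\Gamma}e^{-i\xi\cdot(y+l')}g_l(y+l')=e^{-i\xi\cdot l}h_l(\xi)(y),
\]
where $h_l:\C^d\to\X$ is entire and locally bounded, uniformly in $l$.

Choose $0\le\chi_1\in C_c^\infty$, equal to one near zero, whose $\Gamma^*$-translates sum to one. The Bloch inversion formula reads
\[
e^{tL}g_l(x)=\frac1{|B|}\int_{\R^d}e^{i\xi\cdot(x-l)}\chi_1(\xi)\,[e^{tL(\xi)}h_l(\xi)](x)\,d\xi .
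\]
Let $\chi$ be a cutoff, equal to one near zero and supported in $|\xi|<r_0/2$, with $\chi\chi_1=\chi$. We split
\[
\chi_1e^{tL(\xi)}h_l=q\,m_l+\chi(U-I)q\,e^{tK}\ell h_l+r_l,\qquad m_l=\chi e^{tK}\ell h_l .
\]
By Lemma~\ref{l2.3} and Cauchy's estimates, the $\xi$-derivatives of $r_l$ of order at most $d+1$ are $O(e^{-\nu t})$ in $\X$. Cauchy's estimates on polydiscs of radius $ct^{-1/2}$, together with \eqref{unif}, give
\[
|\nabla_\xi^jm_l|\le Ct^{j/2}e^{-\kappa|\xi|^2t/4},\qquad j\le d+1.
\]
The same bound, with an extra factor $t^{-1/2}$, holds for $\xi\otimes m_l$ and for the middle term, because $U(z)-I=O(|z|)$. Integrating by parts up to $d+1$ times, we find that
\[
\varsigma_l(x)=\frac1{|B|}\int e^{i\xi\cdot(x-l)}m_l(\xi)\,d\xi
\]
satisfies
\[
|\varsigma_l|+t^{1/2}|\nabla\varsigma_l|+t^{1/2}|e^{tL}g_l-q\varsigma_l|\le Ct^{-d/2}\big(1+|x-l|/\sqrt t\,\big)^{-d-1}.
\]
The sum of the right-hand side over $l$ is bounded, so we may take $\varsigma=\re\sum_l\varsigma_l$. Boundedness of the semigroup follows, using \eqref{short} for $t\le2$.
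\end{proof}

\section{Norm estimates for the phase diffusion system}\label{s3}

Fix $\gamma\in[0,1]$ and $\psi_0$ as in \eqref{data}. Put
\[
\cA=\sA(0)\nabla^2,\qquad\cN(\psi)=(\sA(\nabla\psi)-\sA(0))\nabla^2\psi,\qquad\omega(t)=\min\{t^{1/2},t^{\gamma/2}\}.
\]
By \eqref{par}, $e^{t\cA}$ is convolution with $t^{-d/2}H(x/\sqrt t)$, where $H$ is a Schwartz function with integral $I$. Thus
\begin{equation}\label{heat}
\|\nabla^je^{t\cA}g\|\le Ct^{-j/2}\|g\|\quad(j\ge0),\qquad\|\nabla^je^{t\cA}g\|\le Ct^{(\alpha-j)/2}[g]_\alpha\quad(j\ge1).
\end{equation}
For $\alpha\in\{\frac14,\frac12\}$ we use the scaled quantities
\[
|g|_{t,\alpha}=t\|g\|+t^{1+\alpha/2}[g]_\alpha,\qquad\sn{\varphi}_{t,\alpha}=t^{1/2}\|\nabla\varphi\|+|\nabla^2\varphi|_{t,\alpha}.
\]
By interpolation, $\sn\varphi_{t,1/4}\le C\sn\varphi_{t,1/2}$. The next lemma collects standard Schauder estimates.

\begin{lemma}\label{l3.1}
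For all $t>0$ the following assertions hold.
\begin{enumerate}
\item[(i)] $\|e^{t\cA}\psi_0-\psi_0\|+\sn{e^{t\cA}\psi_0}_{t,\alpha}\le C\eps\,\omega(t)$.
\item[(ii)] If $\varphi=\int_0^te^{(t-s)\cA}g(s)\,ds$, then
\[
\|\varphi\|+\sn\varphi_{t,\alpha}\le C\int_0^t|g(s)|_{s,\alpha}\frac{ds}s+C\sup_{t/2\le s\le t}|g(s)|_{s,\alpha}.
\]
\item[(iii)] If $t^{-1/2}(\sn\psi_{t,\alpha}+\sn{\psi'}_{t,\alpha})$ is sufficiently small, then
\[
|\cN(\psi)-\cN(\psi')|_{t,\alpha}\le Ct^{-1/2}\big(\sn\psi_{t,\alpha}+\sn{\psi'}_{t,\alpha}\big)\sn{\psi-\psi'}_{t,\alpha}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Integrate $\psi_0(x-\sqrt t\,y)-\psi_0(x)$, which is bounded by $\eps\omega(t)(1+|y|)$, against $\nabla^jH(y)$ for $j\le3$, and interpolate.

(ii) The first inequality in \eqref{heat} handles the part $s\le t/2$, and also $\|\varphi\|$ and $\|\nabla\varphi\|$. Let $\varphi_1$ be the part $s\ge t/2$ and $S=\sup_{t/2\le s\le t}[g(s)]_\alpha$. The second inequality gives $\|\nabla^2\varphi_1\|\le CSt^{\alpha/2}$ and
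\[
|\nabla^2\varphi_1(x+x')-\nabla^2\varphi_1(x)|\le CS\int_0^\infty\min\{r^{\alpha/2-1},|x'|r^{\alpha/2-3/2}\}\,dr\le CS|x'|^\alpha .
\]

(iii) The norm $\|g\|+t^{\alpha/2}[g]_\alpha$ is submultiplicative. Composition with $\sA$ is Lipschitz near zero in this norm, uniformly in $t$. By interpolation, $\nabla\psi$ has norm at most $Ct^{-1/2}\sn\psi_{t,\alpha}$, and the claim follows.
\end{proof}

We now add jumps. Let $\tau\ge2$, and set
\[
t_n=n\tau,\qquad\rho=\tau^{3/7},\qquad p=\tfrac54-\tfrac\gamma2 .
\]
A sequence of maps $\beta_n:\R^d\to\R^d$, $n\ge2$, is said to have \emph{size} $b$ if
\begin{equation}\label{size}
\|\nabla^j\beta_n\|\le b\,\rho^{-j}t_n^{-p},\qquad j=0,1,2,3 .
\end{equation}
No constant in this section depends on $\tau$.

\begin{lemma}\label{l3.2}
If \eqref{size} holds and $p\le1+\alpha/2$, then $\varphi(t)=\sum_{t_n\le t}e^{(t-t_n)\cA}\beta_n$ satisfies
\[
\|\varphi(t)\|+\sn{\varphi(t)}_{t,\alpha}\le Cb\,\rho^{-2-\alpha}\,t^{1+\alpha/2-p}.
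\]
\end{lemma}

\begin{proof}
Let $s_n=\max\{\rho^2,t-t_n\}\le t$ and $\lambda=1+\alpha/2$. By \eqref{heat} and \eqref{size}, the $j$th derivative of the $n$th term is at most $Cbt_n^{-p}s_n^{-j/2}$ for $j\le3$. So this term contributes at most $Cbt_n^{-p}(t/s_n)^{\lambda}$.

The terms with $t_n\le t/2$ sum to at most $Cbt^{\lambda-p}\sum_nt_n^{-\lambda}\le Cbt^{\lambda-p}\tau^{-\lambda}$. The other terms sum to at most $Cbt^{\lambda-p}\big(\rho^{-2\lambda}+\sum_{l\ge1}(l\tau)^{-\lambda}\big)$. Since $\rho^2\le\tau$, the lemma follows.
\end{proof}

\begin{lemma}\label{l3.3}
There are $E_0,C>0$ such that, if \eqref{size} holds and $E:=\eps+b\rho^{-5/2}\le E_0$, then the equation
\begin{equation}\label{int}
\psi(t)=e^{t\cA}\psi_0+\sum_{t_n\le t}e^{(t-t_n)\cA}\beta_n+\int_0^te^{(t-s)\cA}\cN(\psi(s))\,ds
\end{equation}
has a unique solution with
\begin{equation}\label{psi}
\|\psi(t)-\psi_0\|+\sn{\psi(t)}_{t,1/2}\le CE\,\omega(t),\qquad t>0 .
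\end{equation}
It solves the system in \eqref{CN} between the times $t_n$ and jumps by $\beta_n$ at $t_n$. Its restriction to $t<t_n$ does not depend on $\beta_l$ for $l\ge n$.
\end{lemma}

\begin{proof}
We use the complete metric space of maps satisfying \eqref{psi} for which $\psi(t)-\psi_0$ is continuous in the supremum norm on each $[t_n,t_{n+1})$. The metric is $\sup_t\omega(t)^{-1}(\|\psi-\psi'\|+\sn{\psi-\psi'}_{t,1/2})$.

By Lemmas~\ref{l3.1}(i) and \ref{l3.2}, the first two terms of \eqref{int} satisfy \eqref{psi} with some constant. Take $C$ to be twice that constant. For every $\gamma\in[0,1]$ we have
\[
s^{-1/2}\omega(s)\le1,\qquad\int_0^ts^{-1/2}\omega(s)^2\,\frac{ds}s\le C_\gamma\,\omega(t).
\]
Hence, by Lemma~\ref{l3.1}(ii) and (iii), the integral term has norm $O(E^2)$ and Lipschitz constant $O(E)$. The contraction principle applies for small $E_0$. It applies equally on any finite time interval, which gives the last assertion.
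\end{proof}

We denote by $\bar\psi$ the solution with all $\beta_n=0$.

\section{Nonlinear stability of cellular patterns}\label{s4}

A solution $\psi$ of \eqref{int} has limited regularity, so we insert $J\psi$ into the ansatz.

\begin{lemma}\label{l4.1}
Let $\psi$ be as in Lemma~\ref{l3.3}, with $E$ small, and let $\phi=J\psi$. For $t\ge1$ between the jumps,
\[
\|\nabla\phi\|\le CEt^{(\gamma-1)/2},\qquad\|\nabla^2\phi\|+\|\phi_t\|\le CEt^{\gamma/2-1},\qquad\|\cR[\phi]\|\le CEt^{-p},
\]
with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
Let $G=\sA(\nabla\psi)\nabla^2\psi$, so that $\phi_t=JG$. By \eqref{psi} and Lemma~\ref{l3.1}(iii),
\[
\|\nabla^2\psi\|+\|G\|\le CEt^{\gamma/2-1},\qquad[\nabla^2\psi]_{1/2}+[G]_{1/2}\le CEt^{-p}.
\]
The first two claims follow. For any $g$ and $j\ge1$ we have $\|Jg-g\|+\|\nabla^jJg\|\le C_j[g]_{1/2}$. Consequently $\nabla^j\phi$ for $j\ge3$, $\nabla^j\phi_t$ for $j\ge1$, $JG-G$ and $\nabla^2\phi-\nabla^2\psi$ are all $O(Et^{-p})$.

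Also $\|\nabla\phi-\nabla\psi\|\le C\|\nabla^2\psi\|$ and $t^{\gamma-2}\le t^{-p}$. Therefore $\phi_t-\sA(\nabla\phi)\nabla^2\phi$ and the quadratic terms in Lemma~\ref{l2.2} are $O(Et^{-p})$ as well. That lemma gives the last claim.
\end{proof}

The next lemma is the main step. The exponent in $\rho=\tau^{3/7}$ was chosen so that
\begin{equation}\label{scales}
\tau\rho^{-5/2}=\rho\,\tau^{-1/2}=\tau^{-1/14}.
\end{equation}

\begin{lemma}\label{l4.2}
There are $C_*,\Lambda_0,C'>0$ and $\tau\ge2$ with the following property. Let $\rho^{5/2}\eps\le\Lambda\le\Lambda_0$, $\theta_n=\Lambda t_n^{-p}$ and $n\ge1$. Let $\psi$ solve \eqref{int} with jumps of size $C_*\Lambda$, where $\beta_l=0$ for $l>n$. Suppose that a solution $u$ of \eqref{eq} satisfies
\[
\|u(t_n)-\cU[J\psi(t_n)]\|\le\theta_n .
\]
Then $u$ extends to $[t_n,t_{n+1}]$, and $\|u-\cU[J\psi]\|\le C'\theta_n$ on this interval. Moreover, there is $\beta_{n+1}$ satisfying \eqref{size} with $b=C_*\Lambda$ such that
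\[
\|u(t_{n+1})-\cU[J(\psi(t_{n+1})+\beta_{n+1})]\|\le\theta_{n+1}.
\]
\end{lemma}

\begin{proof}
We shall fix $C_*$, then $\tau$, and then $\Lambda_0$. Constants $C$ are independent of these choices. Constants $C'$ may depend on $C_*$ and $\tau$. Neither depends on $n$ or $\Lambda$.

Put $\phi=J\psi$ and $w=u-\cU[\phi]$. Since $E\le(1+C_*)\Lambda\rho^{-5/2}$, Lemma~\ref{l4.1} and \eqref{scales} give
\begin{equation}\label{res}
\int_{t_n}^{t_{n+1}}\|\cR[\phi]\|\,dt\le C(1+C_*)\tau^{-1/14}\theta_n .
\end{equation}
The remainder solves
\[
w_t=\cD(\nabla)w+Vw-\cR[\phi],\qquad V=\int_0^1f'(\cU[\phi]+sw)\,ds .
\]
As long as $\|w\|\le1$, \eqref{short} yields $\|w\|\le C'\theta_n$. For small $\Lambda_0$ the solution therefore exists on $[t_n,t_{n+1}]$ and obeys this bound.

\emph{Step 1: freezing the pattern.} Fix $x_0$ and let $y_0=\phi(x_0,t_{n+1})$. By Lemma~\ref{l4.1}, on $\R^d\times[t_n,t_{n+1}]$,
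\begin{equation}\label{freeze}
|\phi(x,t)-y_0|+|V(x,t)-f'(u_*(x+y_0))|\le C'\Lambda(1+|x-x_0|).
\end{equation}
Let $w^0$ solve the equation for $w$ with $V$ replaced by $f'(u_*(\cdot+y_0))$, with the same forcing and the same value at $t_n$. Applying \eqref{short} with $\varpi=e^{-|x-x_0|}$ to $w-w^0$, we get $|w-w^0|\le C'\Lambda\theta_n$ for $|x-x_0|\le\rho$.

The equation for $w^0$ is governed by a translate of $L$. By Lemma~\ref{l2.4} and \eqref{res},
\[
\|w^0(t_{n+1})-q(\cdot+y_0)\varsigma\|\le C(1+C_*)\tau^{-1/14}\theta_n,\qquad\|\varsigma\|+\tau^{1/2}\|\nabla\varsigma\|\le C\theta_n
\]
for some $\varsigma$. Put $\widetilde q(x)=q(x+\phi(x,t_{n+1}))$ and $w^-=w(t_{n+1})$. Using \eqref{scales} and \eqref{freeze}, we obtain
\begin{equation}\label{flat}
|w^-(x)-\widetilde q(x)\varsigma(x_0)|\le\delta_*\theta_n\quad\text{for }|x-x_0|\le\rho,\qquad\delta_*=C(1+C_*)\tau^{-1/14}+C'\Lambda .
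\end{equation}
Our choices will ensure $\delta_*\le1$. Since $x_0$ is arbitrary, it follows that $\|w^-\|\le C\theta_n$.

\emph{Step 2: the jump.} As $\rho\to\infty$, the matrix $J_\rho(q^Tq)$ converges uniformly to the mean of $q^Tq$, which is positive definite by (H1). By \eqref{freeze}, for large $\tau$ and small $\Lambda_0$ the matrix $M=J_\rho(\widetilde q^{\,T}\widetilde q)$ satisfies $\|M^{-1}\|\le C$. Define
\[
\beta=\beta_{n+1}=M^{-1}J_\rho(\widetilde q^{\,T}w^-).
\]
Since $\|\nabla^jJ_\rho g\|\le C\rho^{-j}\|g\|$, we have $\|\nabla^j\beta\|\le C_1\rho^{-j}\theta_n$ for $j\le3$, where $C_1$ is independent of $C_*$ and $\tau$. We fix $C_*=4C_1$. As $\theta_n\le4\theta_{n+1}$, condition \eqref{size} holds for $\beta_{n+1}$.

By \eqref{flat} and the definition of $M$, we have $|\beta(x_0)-\varsigma(x_0)|\le C\delta_*\theta_n$. Using \eqref{flat} again at $x=x_0$, we conclude that
\begin{equation}\label{proj}
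\|w^--\widetilde q\beta\|\le C\delta_*\theta_n .
\end{equation}

\emph{Step 3: the new remainder.} Recall that $\partial_yP(y,F)=q(y)+O(|F|)$, and note that $\|J\beta-\beta\|\le C\|\nabla\beta\|$. Taylor's formula at time $t_{n+1}$ gives
\[
\|\cU[\phi+J\beta]-\cU[\phi]-\widetilde q\beta\|\le C(\|\nabla\beta\|+\|\nabla^2\beta\|)+C'\Lambda\|\beta\|\le(C\rho^{-1}+C'\Lambda)\theta_n .
\]
Together with \eqref{proj} this yields
\[
\|u(t_{n+1})-\cU[\phi+J\beta]\|\le(C\delta_*+C\rho^{-1}+C'\Lambda)\theta_n .
\]
Choose $\tau$ large and then $\Lambda_0$ small, so that $\delta_*\le1$ and the last bracket is at most $\frac14$. The right-hand side is then at most $\theta_{n+1}$.
\end{proof}

From now on $\tau$ is fixed, and constants may depend on it.

\begin{proof}[Proof of Theorem~\ref{t1.1}]
By \eqref{data}, the difference $J\psi_0-\psi_0$ and all derivatives $\nabla^jJ\psi_0$, $j\ge1$, are $O(\eps)$. Hence $\|u_0-\cU[J\psi_0]\|\le C\eps$, and $\|\cR[J\psi_0]\|\le C\eps$ by Lemma~\ref{l2.2}. By \eqref{short}, for small $\eps$ the solution exists on $[0,\tau]$ and satisfies $\|u(t)-\cU[J\psi_0]\|\le C\eps$ there. Since $\|\bar\psi(\tau)-\psi_0\|\le C\eps$, it follows that
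\[
\|u(t_1)-\cU[J\bar\psi(t_1)]\|\le C_2\eps .
\]

Put $\Lambda=\max\{C_2\tau^p,\rho^{5/2}\}\eps$, and choose $\eps_0$ so that $\Lambda\le\Lambda_0$. Lemma~\ref{l4.2} applies for $n=1$. By Lemma~\ref{l3.3}, adding the jump $\beta_{n+1}$ does not change $\psi$ before $t_{n+1}$, so Lemma~\ref{l4.2} applies for every $n$ by induction. We obtain a global solution $u$, and a solution $\psi$ of \eqref{int} with $E\le C\eps$, such that
\[
\|u(t)-\cU[J\psi(t)]\|\le C\eps t^{-p},\qquad t\ge\tau .
\]

Set $\phi(t)=J\psi_0$ for $t<\tau$ and $\phi(t)=J\psi(t)$ for $t\ge\tau$. Then \eqref{main2} follows from \eqref{psi}. Estimate \eqref{main1} follows because $p\ge1-\gamma/2$ and $\cU[\phi]-P(\cdot+\phi,\nabla\phi)=O(|\nabla^2\phi|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1.3}]
Here $\gamma=1$ and $p=\frac34$. The difference $\varphi=\psi-\bar\psi$ vanishes for $t<2\tau$ and satisfies
\[
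\varphi(t)=\sum_{t_n\le t}e^{(t-t_n)\cA}\beta_n+\int_0^te^{(t-s)\cA}\big(\cN(\psi)-\cN(\bar\psi)\big)\,ds .
\]
We estimate it with the smaller H\"older exponent $\alpha=\frac14$. Let
\[
S_T=\sup_{0<t\le T}t^{-3/8}\big(\|\varphi(t)\|+\sn{\varphi(t)}_{t,1/4}\big)<\infty.
\]
By Lemma~\ref{l3.2}, the sum contributes at most $C\eps$ to $S_T$. By \eqref{psi} and Lemma~\ref{l3.1}(iii), we have $|\cN(\psi)-\cN(\bar\psi)|_{s,1/4}\le C\eps S_Ts^{3/8}$ for $s\le T$. Lemma~\ref{l3.1}(ii) then gives $S_T\le C\eps+C\eps S_T$. Thus $S_T\le C\eps$ for all $T$ if $\eps_0$ is small.

For $t\ge\tau$ and $j=0,1,2$, the norms $\|\nabla^j(J\psi-\psi)\|$ are at most $C\eps$, $C\eps t^{-1/2}$ and $C\eps t^{-3/4}$, respectively. This proves \eqref{valid} for $t\ge\tau$. For $1\le t<\tau$ it follows from \eqref{main2} and \eqref{psi}.

Finally, if $\psi_0$ is positively homogeneous of degree one, then $\lambda^{-1}\bar\psi(\lambda x,\lambda^2t)$ also satisfies \eqref{int} without jumps, and it satisfies \eqref{psi}. By uniqueness it equals $\bar\psi$. So $\bar\psi$ is self-similar with $\Psi=\bar\psi(1)$, and the convergence follows from \eqref{valid} with $j=1$.
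\end{proof}

\section{Applications to hexagons in the Swift--Hohenberg equation}\label{s5}

The range of $\mu$ in Proposition~\ref{p1.4} is the classical one predicted by the amplitude equations \cite{Ho}. We need (H2) on the whole Brillouin zone, so we include a proof. It uses a reduction to the critical Fourier modes, like that of Mielke \cite{Mi} for rolls.

\begin{proof}[Proof of Proposition~\ref{p1.4}]
Replacing $u$ by $\delta u$ turns \eqref{SH} into
\[
u_t=-(1+\Delta)^2u+\delta^2g(u),\qquad g(u)=\mu u+u^2-u^3.
\]
Let $\Gamma^*$ be generated by $k_0$ and $k_1$. The Fourier coefficients of $h^2$ at the vectors of length $0,1,\sqrt3,2$ are $6,2,2,1$. The coefficient of $h^3$ at $k_j$ is $15$. The assumption on $\mu$ means that $\mu=15A^2-2A$ with $\frac1{15}<A<\frac23$.

\emph{Existence.} Among real periodic functions invariant under rotation by $\pi/3$, the kernel of $(1+\Delta)^2$ is spanned by $h$. Lyapunov--Schmidt reduction leads to the equation $\mu A'+2A'^2-15A'^3=O(\delta^2)$ for the coefficient $A'$ of $h$. The left-hand side vanishes at $A$, with derivative $2A-30A^2\ne0$. We obtain an invariant solution $u_*=Ah+O(\delta^2)$, which is in particular even. Thus (H1) and (H3) hold.

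\emph{Reduction.} The operator $L(\xi)=-(1+(\nabla+i\xi)^2)^2+\delta^2g'(u_*)$ is self-adjoint in $L^2(\T)$. Split this space into the span of the six modes $e^{ik_j\cdot x}$, identified with $\C^6$, and its orthogonal complement.

For $\xi\in B$ we have $|\xi|\le1/\sqrt3$. Hence $(1-|k+\xi|^2)^2\ge\frac19$ for all $k\in\Gamma^*$ with $|k|\ne1$, and the second diagonal block satisfies $L_{22}(\xi)\le-\frac1{10}$ for small $\delta$. The off-diagonal blocks are $O(\delta^2)$. The Schur complement is
\[
S(\xi)=L_{11}-L_{12}L_{22}^{-1}L_{21}=-\Sigma(\xi)+\delta^2M+R(\xi),\qquad\|R\|_{C^2(B)}\le C\delta^4 .
\]
Here $\Sigma=\operatorname{diag}(s_j)$ with $s_j=(2k_j\cdot\xi+|\xi|^2)^2$, and $M_{jl}$ is the Fourier coefficient of $g'(Ah)$ at $k_j-k_l$.

The matrix $M$ is circulant. Its entries for $|k_j-k_l|=0,1,\sqrt3,2$ are
\[
-2A-3A^2,\qquad2A-6A^2,\qquad-6A^2,\qquad-3A^2 .
\]
Its eigenvalues on the vectors $(e^{ijn\pi/3})_j$, for $n=0,\pm1,\pm2,3$, are therefore
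\[
2A-30A^2,\qquad0,\qquad6A^2-4A,\qquad-6A .
\]
So $M\le0$ and $\ker M=\{(k_j\cdot b)_j:b\in\C^2\}$.

\emph{Coercivity.} Write $v\in\C^6$ as $v^0+v^\perp$, with $v^0=(k_j\cdot b)_j\in\ker M$ and $v^\perp\perp\ker M$. Since $s_j+s_{j+3}\ge8(k_j\cdot\xi)^2$, we have
\[
\langle\Sigma v^0,v^0\rangle\ge8\sum_{j=0}^2(k_j\cdot\xi)^2|k_j\cdot b|^2\ge c|\xi|^2|v^0|^2 .
\]
The last step holds because, for nonzero $\xi$ and $b$, at most one of the three numbers $k_j\cdot\xi$ and at most one of the three numbers $k_j\cdot b$ vanishes. It follows that $\langle\Sigma v,v\rangle\ge\frac c2|\xi|^2|v^0|^2-C|v^\perp|^2$. Using $\Sigma\ge c'\delta^2\Sigma$ with a small constant $c'$, we obtain
\begin{equation}\label{coer}
\langle(\Sigma-\delta^2M)v,v\rangle\ge c\,\delta^2(|\xi|^2|v^0|^2+|v^\perp|^2).
\end{equation}

The functions $b\cdot\nabla u_*$ lie in $\ker L(0)$, and by symmetry their components in $\C^6$ fill $\ker M$. Hence $S(0)v^0=0$, and so $R(0)v^0=0$. The reflection $x\mapsto-x$ conjugates $R(\xi)$ to $R(-\xi)$ and acts as $-I$ on $\ker M$. Thus $\langle R(\xi)v^0,v^0\rangle$ is even in $\xi$. Consequently
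\[
|\langle R(\xi)v,v\rangle|\le C\delta^4(|\xi||v^0|+|v^\perp|)^2,
\]
and for small $\delta$ the bound \eqref{coer} holds for $-S(\xi)$, with $c/2$ in place of $c$.

Finally, for a function with components $(v,v_2)$, the quadratic form of $L(\xi)$ equals
\[
\langle Sv,v\rangle+\big\langle L_{22}(v_2+L_{22}^{-1}L_{21}v),\,v_2+L_{22}^{-1}L_{21}v\big\rangle .
\]
Hence $L(\xi)\le-\kappa_0|\xi|^2$ for some $\kappa_0>0$ depending on $\delta$, and $\dim\ker L(0)=2$. This is (H2).
\end{proof}

\appendix
\section{An Example}\label{sA}

We show that (H3) cannot be dropped, even for reaction-diffusion systems with equal diffusion coefficients. We use Brenner's theorem \cite{Br}: if $H_1,\dots,H_d$ are Hermitian matrices and $\exp(i\sum_j\xi_jH_j)$ is an $L^p$ Fourier multiplier for some $p\ne2$, then the $H_j$ commute.

Let $W=\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, let $k>0$ be small, and let $r^2=1-k^2$. Consider
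\[
\partial_tA_j=\Delta A_j+(1-|A_j|^2)A_j+iA_j\sum_{l=1}^2W_{jl}(|A_l|^2-r^2),\qquad j=1,2,\quad x\in\R^2,
\]
as a real system with $N=4$. It has the stationary solution $u_*=(re^{ikx_1},re^{ikx_2})$.

\begin{proposition}
For small $k>0$, Hypotheses (H1) and (H2) hold for $u_*$, but the conclusion of Corollary~\ref{c1.2} fails.
\end{proposition}

\begin{proof}
Hypothesis (H1) is clear. In the variables $A_j=re^{ikx_j}(1+v_j+i\varphi_j)$ the linearization has constant coefficients, with symbol
\[
\mathsf M(\xi)=-|\xi|^2I+\begin{pmatrix}-2r^2I&-2ik\Xi\\2ik\Xi+2r^2W&0\end{pmatrix},\qquad\Xi=\operatorname{diag}(\xi_1,\xi_2).
\]
Its eigenvalues are $\lambda=-|\xi|^2-r^2\pm\sqrt{r^4+z}$, where $z$ is an eigenvalue of $4k^2\Xi^2-4ikr^2\Xi W$. Conjugation by $W^{1/2}$ makes the second summand of this matrix skew-Hermitian. Hence
\[
|\re z|\le Ck^2|\xi|^2,\qquad|z|\le C(k|\xi|+k^2|\xi|^2).
\]
We use Taylor's formula when $k|\xi|$ is small, and $|\sqrt{r^4+z}|\le r^2+|z|^{1/2}$ otherwise. In both cases $\re\lambda\le-(1-Ck^2)|\xi|^2$. The eigenvalues of $\mathsf M(0)$ are $0$ and $-2r^2$, each of multiplicity two. Since $\sigma(L(\xi))$ is the union of the spectra of $\mathsf M$ over $\xi+\Gamma^*$, (H2) follows.

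Suppose that the conclusion of Corollary~\ref{c1.2} holds. Differentiating with respect to the initial data at fixed $t$ shows that $e^{tL}$ is bounded in the supremum norm, uniformly in $t$. Then the matrices $e^{\mathsf M(s\xi)/s}$, $s>0$, are Fourier transforms of measures of uniformly bounded variation.

The zero eigenvalue of $\mathsf M(0)$ is semisimple, with projection $(v,\varphi)\mapsto(0,\varphi+Wv)$. By first-order perturbation theory, the $\varphi\varphi$-block of $e^{\mathsf M(s\xi)/s}$ converges locally uniformly to $e^{-2ikW\Xi}$ as $s\to0$. So the limit is the Fourier transform of a finite measure, and hence so is
\[
\exp(-2ikW^{1/2}\Xi W^{1/2})=\exp\big(-2ik(\xi_1a_1a_1^T+\xi_2a_2a_2^T)\big),\qquad a_j=W^{1/2}e_j .
\]
The vectors $a_1$ and $a_2$ are neither parallel nor orthogonal, so $a_1a_1^T$ and $a_2a_2^T$ do not commute. This contradicts Brenner's theorem.
\end{proof}

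\end{document}
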